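\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.9cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Prop}[Th]{Proposition}
\theoremstyle{definition}
\newtheorem{Rem}[Th]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\eps}{\epsilon}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\Jc}{\mathcal{J}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\vol}{\operatorname{vol}}

\begin{document}

\title[Exit from a Strange Attractor]{Eyring--Kramers Asymptotics for Exit from a Strange Attractor}
\author{Claude}
\date{Autonomous unpublished manuscript}

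\begin{abstract}
We study the time it takes small Gaussian noise to drive a periodically forced system, or a map, away from a hyperbolic strange attractor. Assuming that the optimal escape path is unique and nondegenerate, we prove that the exit time is asymptotically exponential, and we compute its rate up to a factor $1+o(1)$, in any dimension. The rate is a Laplace integral with respect to the SRB measure. If the stable direction is one-dimensional, the prefactor of the Arrhenius exponential is a power of the noise strength, with an exponent determined by the multipliers of one periodic orbit on the attractor, times a nonconstant log-periodic function. Thus the classical form of the Eyring--Kramers law fails for such attractors. The correction is the polynomially small probability of an atypically long stay near an unstable orbit.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

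A dynamical system perturbed by Gaussian noise of small strength $\eps$ leaves the vicinity of an attractor after a time of logarithmic order $V/\eps^2$, where $V$ is the least action of an escape path. This statement of the Freidlin--Wentzell (FW) theory \cite{FW,Kif90} applies to attractors of any kind. The Eyring--Kramers law refines it by giving the escape rate up to a factor $1+o(1)$. It was proved for reversible diffusions in \cite{BEGK} and for non-reversible diffusions with a Gibbs invariant measure in \cite{LMS,LS}. Formal derivations for general drifts and for periodic forcing are given in \cite{BR} and \cite{LRH,MS}; see also \cite{BG} for rigorous results on the passage through an unstable periodic orbit. In these works the attractor is an equilibrium or a periodic orbit.

Small probabilities of another kind appear near unstable equilibria. Bakhtin and Chen \cite{BC1,BC2} showed that atypical exit times and exit locations near a repelling equilibrium have probabilities that are powers of $\eps$. The exponents are made of ratios of eigenvalues, and the events are produced by abnormally long stays near the equilibrium. In \cite{BCP}, the same mechanism was shown to govern transitions in planar heteroclinic networks. The question behind this line of work is how noisy systems behave over long times, beyond the precision of the FW theory, when their recurrent set contains unstable orbits.

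\medskip

In the present paper we answer this question for the exit from a hyperbolic strange attractor $\Lambda$, which contains infinitely many unstable periodic orbits. It turns out that the two kinds of rare events act together. We consider periodically forced diffusions
\begin{equation}\label{eq:SDE}
dX_t=b(t,X_t)\,dt+\eps\sigma\,dW_t,
\end{equation}
as well as maps with additive Gaussian noise. The exit may happen over a saddle orbit on the boundary of the basin, or through a smooth surface inside the basin. We prove that the exit time is asymptotically exponential with rate
\begin{equation}\label{eq:intro1}
r_\eps=A\,\eps\int e^{-I(y)/\eps^2}\,\mu(dy).
\end{equation}
Here $\mu$ is the Sinai--Ruelle--Bowen (SRB) measure of $\Lambda$, the function $I(y)$ is the cost of escaping after following the past orbit of $y\in\Lambda$, and $A$ is an explicit constant.

For a stable periodic orbit of \eqref{eq:SDE}, $\mu$ would be a point mass, and \eqref{eq:intro1} would become the law $r_\eps=A\eps e^{-V/\eps^2}$ of \cite{LRH,MS}. For a strange attractor the integral probes the fractal structure of $\mu$ at scale $\eps^2$. We evaluate it when the stable direction is one-dimensional, which covers all hyperbolic strange attractors of planar maps and of periodically forced planar systems. In this case the optimal path emanates from a periodic orbit $O\in\Lambda$, and
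\begin{equation}\label{eq:intro2}
r_\eps=\eps^{1+2\gamma}\big(\Theta(\log\eps)+o(1)\big)e^{-V/\eps^2},\qquad
\gamma=\frac u2+\frac{\log\beta}{|\log\alpha|}.
\end{equation}
Here $u$ is the unstable dimension, $\alpha$ is the stable multiplier of $O$, and $\beta$ is the modulus of the product of its unstable multipliers. The function $\Theta$ is positive, periodic and never constant, so there is no Eyring--Kramers constant.

We are not aware of an earlier rigorous result beyond the exponential order for the escape from a chaotic attractor, but the problem has a long history in physics. Quasipotentials of chaotic attractors were studied in \cite{Gra,GHT}, and escape by way of embedded periodic orbits was observed in \cite{KLMM}. For $u=1$, the number $\gamma$ is the critical exponent of a heteroclinic crisis found in \cite{GOY}. The idea that noise causes escape by creating a temporary crisis underlies the scaling law proposed in \cite{SOG}, and rates for one-dimensional maps near a crisis were derived in \cite{Rei}. Our results hold at any distance from a crisis.

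We discuss a model case in Section~\ref{sec:heur}. The setting and the results are in Section~\ref{sec:setting}, and the proofs are in Sections~\ref{sec:main}--\ref{sec:dense}.

The proof combines two classical techniques. One is the comparison of noisy trajectories with true orbits by shadowing, which goes back to Kifer's work on stochastic stability \cite{Kif88}. The other is the Laplace method for Gaussian measures on Banach spaces \cite{ER}. We use the shadowing orbit as a variable of integration, so that the Laplace method is applied with the past orbit fixed.

Two natural cases are not treated here. For autonomous flows one has to handle the neutral direction along the flow. For attractors that are not uniformly hyperbolic, such as those of Lorenz and H\'enon, the shadowing that we rely on is not available.

\section{A heuristic computation for a model case}\label{sec:heur}

Nothing in this section is used in the proofs. Locally, a planar hyperbolic attractor is the product of an interval and a Cantor set. Let us treat the coordinate $p$ along the interval as an independent uniform variable on $[-1,1]$, and let the transversal coordinate evolve by
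\[
v_{n+1}=\alpha v_n-s_n+\eps\xi_n,\qquad 0<\alpha<1/2 .
\]
The $\xi_n$ are standard Gaussian. The symbols $s_n\in\{0,1\}$ model the chaotic motion; they are independent, with $\PP\{s_n=0\}=1/\beta$. The sequence of zeros represents a saddle $O$ at the edge $v=0$ of the attractor.

In the stationary regime, $v=-S+\eps_1Z$, where $S=\sum_{k\ge0}\alpha^ks_{-k}$, $Z$ is standard Gaussian, and $\eps_1=\eps/\sqrt{1-\alpha^2}$. The probability of being beyond the curve $v=1+p^2$ is
\[
\PP\{\eps_1Z>1+p^2+S\}\approx\frac{\eps_1}{\sqrt{2\pi}}\,e^{-1/(2\eps_1^2)}\;\EE e^{-p^2/\eps_1^2}\;\EE e^{-S/\eps_1^2}.
\]
The first expectation is of order $\eps$. The second one is the value at $a=\eps_1^2$ of
\[
\prod_{k\ge0}\Big(\beta^{-1}+(1-\beta^{-1})e^{-\alpha^k/a}\Big).
\]
Replacing a small $a$ by $\alpha a$ adds one factor close to $1/\beta$. So the product behaves like $a^{\log\beta/|\log\alpha|}$ times a periodic function of $\log a$, and we arrive at \eqref{eq:intro2} with $u=1$.

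The computation also shows the mechanism. The main contribution comes from $S\lesssim\eps^2$. This means that, before escaping, the system stays near $O$ for $n\approx2\log\eps^{-1}/|\log\alpha|$ steps, which is twice the time the contraction needs to reach the scale of the noise. Such a stay is an atypical event of the kind studied in \cite{BC1,BC2}. Its probability $\beta^{-n}$ is the anomalous power of $\eps$.

\section{Setting and the main results}\label{sec:setting}

We consider Markov chains $X_{n+1}=F(X_n,\eps\xi_n)$ in $\R^d$. The $\xi_n$ are independent centered Gaussian elements of a Banach space $(B,\|\cdot\|)$ with Cameron--Martin space $H_0$. We allow two models.
\begin{itemize}
\item[(a)] $F(x,w)=f(x)+w$, where $f$ is a smooth diffeomorphism onto its image, and the $\xi_n$ are standard Gaussian vectors in $B=H_0=\R^d$.
\item[(b)] $X_n$ is the solution of \eqref{eq:SDE} at time $n$. Here $b$ is smooth, $1$-periodic in $t$, and has bounded derivatives, and $\sigma$ is a constant invertible matrix. The $\xi_n$ are the increments of $W$ over unit intervals, $B=C_0([0,1],\R^d)$, and $F$ is the time-one map.
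\end{itemize}
In both models $F$ is smooth, $F(\cdot,w)$ is a diffeomorphism onto its image, $D_wF$ maps $H_0$ onto $\R^d$, and the embedding $H_0\subset B$ is compact. On bounded sets, the one-step transition density has Lipschitz constant at most $\eps^{-C}$; in (b) this follows from the usual Malliavin estimates \cite{Nua}. We put $f=F(\cdot,0)$ and assume that
\begin{itemize}
\item $\Lambda$ is a topologically mixing hyperbolic attractor of $f$, with splitting $E^u\oplus E^s$, unstable dimension $u\ge1$, and SRB measure $\mu$;
\item $D$ is a bounded open set containing $\Lambda$.
\end{itemize}
We are interested in $\tau=\min\{n:X_n\notin D\}$.

Let $H=\ell^2(\Z;H_0)$, with norm $|\cdot|$. A \emph{path} is a sequence $x_{n+1}=F(x_n,h_n)$ with $h\in H$, and its \emph{action} is $|h|^2/2$. It is an \emph{escape path} if $\dist(x_n,\Lambda)\to0$ as $n\to-\infty$, and it either leaves $D$ or fails to converge to $\Lambda$ as $n\to+\infty$. Let $V$ be the infimum of the action over escape paths. Then $V>0$, since small controls cannot move a path far from $\Lambda$.

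\begin{itemize}
\item[(H1)] Up to a time shift, exactly one escape path $(x^*,h^*)$ has action $V$. This path, the \emph{instanton}, is of one of two types.
\begin{itemize}
\item[(I)] It first leaves $D$ at a point of $\partial D$ near which $D=\{g<0\}$, with $g$ smooth and $\nabla g\ne0$. The images of this point under $f^n$, $n\ge1$, lie in $D$ and converge to $\Lambda$.
\item[(II)] It stays in $D$ and converges to a hyperbolic periodic orbit $Q\subset D$, disjoint from $\Lambda$, with exactly one multiplier outside the unit circle, which is positive. The orbits on one branch of $W^u(Q)$ stay in $D$ and converge to $\Lambda$. Those on the other branch leave $\overline D$.
\end{itemize}
\end{itemize}
Type (II) is the Eyring--Kramers situation of a transition over a saddle.

To state the second assumption, we parametrize the trajectories near the instanton. Shift time so that $x^*_n$ is sufficiently close to $\Lambda$, and $h_n^*$ is sufficiently small, for all $n\le0$. Let $\ell:\R^d\to\R^u$ be a linear map whose kernel $E$ is the stable space at a point of $\Lambda$ close to $x_0^*$. Let $y\in\Lambda$ be near $x_0^*$, and let $\omega\in\ell^\infty(\Z;B)$ be near $h^*$. By shadowing, there is a unique sequence $x_n(y,\omega)$ such that
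\[
x_{n+1}=F(x_n,\omega_n),\qquad x_n\text{ is close to }f^ny\text{ for }n\le0,\qquad \ell x_0=\ell y.
\]
The instanton is $x_n(y^*,h^*)$ for a unique $y^*\in\Lambda$.

Next we define a time $m\ge1$ and a function $G$. For type (I), $m$ is the exit time of $x^*$, and $G(x,\omega)=g(x)$. For type (II), $m$ is a large time. The points near $x^*_m$ whose trajectories under $F(\cdot,\omega_n)$, $n\ge m$, stay near $Q$ form a smooth hypersurface. We let $G(x,\omega)$ be the signed distance from $x$ to this hypersurface along the unstable direction of $Q$, positive towards the branch that leaves $\overline D$. In both cases we put
\[
\Phi(y,\omega)=G\big(x_m(y,\omega),\omega\big).
\]
If $h\in H$ and $\Phi(y,h)=0$, then $x_n(y,h)$ is an escape path.

\begin{itemize}
\item[(H2)] On the Hilbert manifold $\{(y,h):\ y\in W^u_{\rm loc}(y^*),\ \Phi(y,h)=0\}$, the Hessian of the action at its minimum $(y^*,h^*)$ is positive definite.
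\end{itemize}
This is the usual nondegeneracy of the second variation of the action.

As we check in Section~\ref{sec:prelim}, for $y$ in a neighborhood $Y$ of $y^*$ in $\Lambda$, the action has a unique minimizer $h(y)$ near $h^*$ on $\{\Phi(y,\cdot)=0\}$. It satisfies $h(y)=\lambda(y)\nabla_h\Phi(y,h(y))$ with $\lambda(y)>0$. We define
\[
I(y)=\tfrac12|h(y)|^2,\qquad q_y=\lambda(y)D_h^2\Phi(y,h(y)).
\]
The form $q_y$ restricted to $h(y)^\perp\subset H$ defines a trace class operator $\Kc_y<1$. Finally, with $F_k=F(\cdot,h_k^*)$, let
\[
J=\lim_{n\to\infty}\frac{\Jac\big(\ell\,Df^n(f^{-n}y^*)\,\big|\,E^u(f^{-n}y^*)\big)}{\Jac\big(\ell\,D(F_{-1}\circ\dots\circ F_{-n})(x^*_{-n})\,\big|\,E^u(f^{-n}y^*)\big)}\in(0,\infty),
\]
where $\Jac$ is the factor by which $u$-dimensional volume is multiplied.

\begin{Th}\label{th:main}
Assume {\rm(H1)} and {\rm(H2)}, and put
\begin{equation}\label{eq:rate}
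r_\eps=\frac{J\,\eps}{2\sqrt{\pi V\det(1-\Kc_{y^*})}}\int_Ye^{-I(y)/\eps^2}\,\mu(dy).
\end{equation}
If the $f$-orbit of $X_0=x$ stays in $D$ and converges to $\Lambda$, then
\[
\lim_{\eps\to0}\PP\{r_\eps\tau>t\}=e^{-t},\qquad t\ge0 .
\]
Suppose, in addition, that the expected time to enter any given neighborhood of $\Lambda$ or to leave $D$ is $O(1/r_\eps)$, uniformly over starting points in $D$. Then $r_\eps\EE\tau\to1$.
\end{Th}

\begin{Th}\label{th:codim}
Assume {\rm(H1)}, {\rm(H2)} and $\dim E^s=1$. Then $y^*$ lies on the unstable manifold of a periodic point $O\in\Lambda$. Take a period $k$ of $O$ for which the stable multiplier $\alpha$ of $f^k$ is positive, and let $\beta=\Jac(Df^k|E^u(O))$. Then
\[
r_\eps=\eps^{\,1+u+2\log\beta/|\log\alpha|}\,\big(\Theta(\log\eps)+o(1)\big)\,e^{-V/\eps^2},\qquad\eps\to0,
\]
where $\Theta$ is continuous, positive, periodic with period $|\log\alpha|/2$, and not constant.
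\end{Th}

\begin{Rem}
For any stable dimension, \eqref{eq:lower} and \eqref{eq:transversal} below give $\eps^C\le r_\eps e^{V/\eps^2}=o(\eps^{1+u})$. So the prefactor is always of smaller order than for a stable periodic orbit.
\end{Rem}

The next statement shows that, at least for maps, the two assumptions exclude only exceptional situations.

\begin{Prop}\label{prop:dense}
In model {\rm(a)}, suppose that some escape path of action $V$ is of type {\rm(I)} or {\rm(II)}. Then there are maps that coincide with $f$ near $\Lambda$, are arbitrarily $C^\infty$-close to $f$, and satisfy {\rm(H1)} and {\rm(H2)} with an instanton of that type.
\end{Prop}

For example, the proposition applies whenever $\partial D$ is smooth, $f(\overline D)\subset D$, and $\overline D$ lies in the basin of $\Lambda$.

\medskip

The plan of the proof is to compute the probability of escaping at one prescribed time, after a period of about $\log^2\eps$ steps. A large deviation argument confines the noise to a neighborhood of $h^*$. During the first part of the period, the noise spreads the law of the process along unstable disks. During the second part, we replace the starting point by the true orbit that shadows the trajectory. For each such orbit we integrate out the noise by the Laplace method. The orbits themselves then equidistribute with respect to $\mu$.

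\section{Proof of the main result}\label{sec:main}

Fix a small open set $U\supset\Lambda$ with $\overline U\subset D$, $f(\overline U)\subset U$ and $\bigcap_nf^n(\overline U)=\Lambda$. Enlarging it slightly, we may assume that no $x^*_n$ lies on $\partial U$. Call a time $n$ a \emph{visit} of a trajectory if the trajectory is in $U$ at time $n$ and has not left $D$ before. Put
\[
N=\lceil\log^2\eps\rceil .
\]
Let $\Ec_M$ be the event that $M$ is a visit and none of $M+1,\dots,M+N$ is. Let $\vartheta$ be the least $M$ for which $\Ec_M$ occurs. Note that $\vartheta<\tau$, and that $\vartheta+N$ is a stopping time.

Theorem~\ref{th:main} follows from the next result, which is proved in Section~\ref{sec:instanton}.

\begin{Prop}\label{prop:window}
Uniformly in $X_0=x\in U$ and $3N\le M\le4N$,
\[
(1-o(1))\,r_\eps\le\PP\{\vartheta=M,\ \tau\le M+N\}\le\PP(\Ec_M)\le(1+o(1))\,r_\eps .
\]
\end{Prop}

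\begin{proof}[Proof of Theorem~\ref{th:main}]
With probability $1-o(1)$, the process enters $U$ in bounded time. So we may assume $x\in U$. Uniformly in $x\in U$, the process stays in $U$ for $5N$ steps with probability $1-o(1)$. In particular, $\PP\{\vartheta<4N\}\to0$.

Let $n\ge4N$. Let $s$ be the first visit that is not earlier than $n-4N$, and put $S=\{s\le n-3N,\ \vartheta\ge s\}$. This event is determined by the trajectory up to time $s$, and it contains $\{\vartheta\ge n\}$. The strong Markov property at $s$ gives $\PP\{\vartheta\ge n\}=(1-o(1))\PP(S)$. Together with Proposition~\ref{prop:window}, it also shows that both $\PP\{\vartheta=n\}$ and $\PP\{\vartheta=n,\ \tau\le n+N\}$ are equal to
\[
(1+o(1))\,r_\eps\,\PP\{\vartheta\ge n\},
\]
uniformly in $n\ge4N$ and $x\in U$. Hence $r_\eps\vartheta$ converges in law to a standard exponential variable, $r_\eps\EE\vartheta\to1$, and $\PP\{\vartheta<\tau\le\vartheta+N\}\to1$. Since $r_\eps N\to0$, the first claim follows.

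For the second claim, let $T_\eps=\sup_{x\in U}\EE\tau$. It is finite because $D$ is bounded and the noise is nondegenerate. Restarting the process at time $\vartheta+N$ on the event $\{\tau>\vartheta+N\}$, we get $T_\eps\le(1+o(1))/r_\eps+o(1)\big(O(1/r_\eps)+T_\eps\big)$. Thus $\limsup r_\eps T_\eps\le1$. The lower bound follows from Fatou's lemma.
\end{proof}

\section{Escape along the instanton}\label{sec:instanton}

\subsection{Preliminaries}\label{sec:prelim}
We take $U$ so small that the invariant cone fields of $f$ extend to a neighborhood of $\overline U$. An \emph{admissible disk} is a $u$-dimensional disk $\Delta$ of a fixed small radius that meets $U$, is tangent to the unstable cones, and has curvature bounded by a suitable constant. We write $\frac12\Delta$ and $\frac34\Delta$ for the concentric smaller disks.

Fix $\eta_0>0$, much smaller than this radius, such that the maps $F(\cdot,w)$ with $\|w\|\le\eta_0$ preserve the cones and send $\overline U$ into $U$. The time origin is chosen so that $\|h_n^*\|\le\eta_0/2$ and $\dist(x_n^*,\Lambda)\le\eta_0$ for $n\le0$. Let $m_0\ge0$ be the last visit of the instanton. We may assume that $m>m_0$.

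We use the following standard facts, with constants $C$ and $\kappa<1$; see \cite{KH,Bow,Via,GL}.
\begin{itemize}
\item[(F1)] Along trajectories in $U$ with $\|\omega_n\|\le\eta_0$, the linearized equation has an exponential dichotomy. Impose the condition $\ell v_0=0$, together with either boundedness as $n\to-\infty$ or tangency to an admissible disk at the initial time. Then the Green function is $O(\kappa^{|n-k|})$. The corresponding nonlinear shadowing problems have locally unique solutions, which are smooth in $\omega$. The same holds for the stable manifold problem near $Q$.
\item[(F2)] Locally, $\mu$ is an integral of measures with continuous positive densities on unstable plaques, against a nonatomic transversal measure. Every ball of small radius $r$ centered in $\Lambda$ has measure at least $r^C$.
\item[(F3)] Let $\Delta$ be admissible, let $\rho$ be a Lipschitz function with compact support in $\Delta$, and let $\psi$ be $a$-H\"older. Then, with $C$ and $\kappa$ depending on $a$,
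\[
\Big|\int_\Delta\rho\cdot\psi\circ f^n\,d\vol-\int_\Delta\rho\,d\vol\int\psi\,d\mu\Big|\le C\kappa^n\Lip(\rho)\,\|\psi\|_{C^a}.
\]
\end{itemize}

By (F1), two trajectories with the same noise that stay close to each other in $U$ during $[-k,0]$ satisfy
\begin{equation}\label{eq:stab}
|x_0-x_0'|\le C\big(\kappa^k+|\ell(x_0-x_0')|\big).
\end{equation}
The past orbits of $y,y'\in\Lambda$ stay close for $c\log|y-y'|^{-1}$ steps, so $\Phi$ is H\"older in $y$. Along an unstable plaque, $x_n(y,\omega)$ depends on $y$ only through the boundary value $\ell y$. So $\Phi$ is smooth along plaques.

Fix $\theta<1$ with $\theta^3>\kappa$, and put $|w|_*=\sup_n\theta^{|n|}\|w_n\|$. The $j$-th variation of the trajectory solves the linearized equation with a forcing term that grows at most like $\theta^{-j|n|}$. Hence (F1) gives
\begin{equation}\label{eq:der}
|D^j_\omega\Phi(y,\omega)(w_1,\dots,w_j)|\le C|w_1|_*\cdots|w_j|_*,\qquad j=1,2,3 .
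\end{equation}
By dominated convergence in the sums over the Green function, these forms are continuous in $(y,\omega)$ in the corresponding operator norms. So are the derivatives along plaques.

The derivative of $\Phi$ in $\omega_{m-1}$ is nonzero, because $D_wF$ is onto. Therefore $h^*=\lambda\nabla_h\Phi$ with $\lambda\ne0$, and the derivative of $\Phi$ along $W^u_{\rm loc}(y^*)$ vanishes. Small positive values of $\Phi$ also give escape paths (see the proof of Lemma~\ref{lem:decide}), so $\lambda>0$.

The embedding of $H$ into the space normed by $|\cdot|_*$ is compact. So the operator $\Kc_{y^*}$ is compact, and (H2) gives $\Kc_{y^*}\le1-c$. The implicit function theorem now yields $h(y)$ and $\lambda(y)$, continuous in $y$, with $\Kc_y\le1-c/2$. By \eqref{eq:der}, $w\mapsto\langle h(y),w\rangle$ is bounded by $C|w|_*$, and
\begin{equation}\label{eq:decay}
|h_n(y)|_{H_0}\le C\theta^{|n|}.
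\end{equation}
The function $I$ is H\"older. By (H1) and \eqref{eq:stab}, $I(y)>V$ for $y\ne y^*$. So shrinking $Y$ changes $r_\eps$ only by a factor $1+o(1)$, and (F2) gives
\begin{equation}\label{eq:lower}
r_\eps\ge\eps^Ce^{-V/\eps^2}.
\end{equation}
We call a quantity \emph{negligible} if it is $O(\eps^Ke^{-V/\eps^2})$ for every $K$.

\subsection{Derivation of Proposition~\ref{prop:window} from auxiliary results}
We shift time so that $M$ becomes $m_0$. The process then starts from $x\in U$ at time $n_0=m_0-M\le-2N$. We write $\Ec$ for the shifted event $\Ec_M$, and $\omega_n=\eps\xi_n$. We need four lemmas.

\begin{Lemma}\label{lem:local}
For every $\eta>0$ there is $c>0$ such that, for small $\eps$, the probability that $\Ec$ holds but
\begin{equation}\label{eq:near}
|X_0-x_0^*|<\eta,\qquad\|\omega_n-h_n^*\|<\eta\quad(n_0\le n<m_0+N)
\end{equation}
fails is at most $e^{-(V+c)/\eps^2}$.
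\end{Lemma}

\begin{Lemma}\label{lem:decide}
Let $\eta$ and then $\eps$ be small. Suppose that $X_n\in U$ for $n_0\le n\le0$, and that \eqref{eq:near} holds for $n\ge0$. Put $\omega_n=0$ for $n\ge m_0+N$. If $G(X_m,\omega)>\eps^3$, then $\vartheta=m_0$ and $\tau\le m_0+N$. If $G(X_m,\omega)<-\eps^3$, then $\Ec$ fails.
\end{Lemma}

\begin{Lemma}\label{lem:disks}
There is a random variable $\chi\in[0,1]$, determined by the noise before time $-N$, with the following properties. We have $\EE\chi\to1$, and $\chi=1$ on the event \eqref{eq:near} if $\eta$ is small. If $\chi>0$, then $X_n\in U$ for $n_0\le n\le-N$. Finally,
\[
\EE[\chi;\ X_{-N}\in\cdot\,]=\int\rho\vol_\Delta\ \mm(d\Delta,d\rho),\qquad\int\Lip(\rho)\,d\mm\le C,
\]
where the disks $\Delta$ are admissible and the densities $\rho\ge0$ vanish outside $\frac12\Delta$.
\end{Lemma}

From now on, $\omega$ denotes the noise on $[-N,m_0+N)$ extended by zero. We write $h^N(y)$ for the same truncation of $h(y)$.

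\begin{Lemma}\label{lem:laplace}
There are $\eta_1,c>0$ such that, uniformly in $y$ near $y^*$ and in $|a|\le2\eps^3$,
\begin{gather*}
\PP\big\{\|\omega-h^N(y)\|_\infty\le\eps^{1/2},\ \Phi(y,\omega)>a\big\}=\big(A(y)+o(1)\big)\,\eps\,e^{-I(y)/\eps^2},\\
\PP\big\{\eps^{1/2}<\|\omega-h^N(y)\|_\infty\le\eta_1,\ \Phi(y,\omega)>a\big\}\le e^{-c/\eps}e^{-I(y)/\eps^2}.
\end{gather*}
The function $A(y)=\big(4\pi I(y)\det(1-\Kc_y)\big)^{-1/2}$ is continuous.
\end{Lemma}

\begin{proof}[Proof of Proposition~\ref{prop:window}]
Step 1. We change variables on an admissible disk $\Delta$. For $z\in\frac34\Delta$, put $z_n=f^{n+N}z$, and let $y=y(z)$ be a point of $\Lambda$ nearest to $z_0$. Then $|z_0-y|\le C\kappa^N$.

Suppose that $y\in Y$ and that $\omega$ is close to $h^*$. By (F1), there is a unique $\hat x=\hat x(z,\omega)\in\Delta$ such that the trajectory with $X_{-N}=\hat x$ stays close to $(z_n)$ up to time $0$ and satisfies $\ell X_0=\ell z_0$. Moreover,
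\begin{equation}\label{eq:shadow}
|X_n-z_n|\le C\sum_{-N\le k<0}\kappa^{|n-k|}\|\omega_k\|,\qquad-N\le n\le0 .
\end{equation}
For fixed $\omega$, the map $z\mapsto\hat x$ is injective. Differentiating the identity $\ell X_0=\ell z_0$, we find its Jacobian:
\[
\Jc(z,\omega)=\frac{\Jac(\ell\,Df^N(z)\,|\,T_z\Delta)}{\Jac(\ell\,\partial X_0/\partial\hat x\,|\,T_{\hat x}\Delta)} .
\]

Conversely, given $Y$, if $\eta$ is small, then every trajectory that starts in $\frac12\Delta$ and satisfies \eqref{eq:near} arises in this way with $y(z)\in Y$. Indeed, (F1) provides $z$. The trajectory follows $x^*$ for a long time before time $0$, so $z_0$ is close to $y^*$ by \eqref{eq:stab}.

The past orbits of $z_0$ and $y$ stay close for $cN$ steps. So \eqref{eq:stab} gives $|X_0-x_0(y,\omega)|\le Ce^{-cN}$, and hence
\[
G(X_m,\omega)=\Phi(y,\omega)+O(e^{-cN}).
\]
Lemmas~\ref{lem:local}--\ref{lem:disks}, the Markov property at time $-N$, and Fubini's theorem now show that, up to a negligible term,
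\begin{equation}\label{eq:upper}
\PP(\Ec)\le\int d\mm\int_{\frac34\Delta}\mathbf 1_Y(y)\,\EE\big[\rho(\hat x)\Jc;\ \|\omega-h^N(y)\|_\infty\le\eta_1,\ \Phi(y,\omega)>-2\eps^3\big]\,dz .
\end{equation}
If $Y$ is small, they also show that $\PP\{\vartheta=m_0,\ \tau\le m_0+N\}$ is at least the same integral with $\eta_1$ replaced by $\eps^{1/2}$ and $-2\eps^3$ replaced by $2\eps^3$. We always have $\Jc\le e^{CN}$ and $\rho\le C\Lip(\rho)$. By the second estimate of Lemma~\ref{lem:laplace}, replacing $\eta_1$ by $\eps^{1/2}$ in \eqref{eq:upper} makes a negligible difference.

\smallskip
Step 2. We evaluate $\rho(\hat x)\Jc$ when $\|\omega-h^N(y)\|_\infty\le\eps^{1/2}$. By \eqref{eq:decay} and \eqref{eq:shadow},
\[
\|\omega_n\|+|X_n-z_n|\le C(\eps^{1/2}+\theta^{|n|}),\qquad -N\le n<0 .
\]
In particular, $|\rho(\hat x)-\rho(z)|\le C\eps^{1/2}\Lip(\rho)$.

Let $T_n$ and $T_n'$ be the images of $T_z\Delta$ and $T_{\hat x}\Delta$ at time $n$. The dynamics contracts the planes in the unstable cone, so the angle between $T_n$ and $T_n'$ obeys the same bound. We have
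\[
\log\Jc=\log\frac{\Jac(\ell|T_0)}{\Jac(\ell|T'_0)}+\sum_{n=-N}^{-1}\log\frac{\Jac(Df(z_n)|T_n)}{\Jac(D_xF(X_n,\omega_n)|T_n')} .
\]
The $n$-th term of the sum is $O(\eps^{1/2}+\theta^{|n|})$, and $N\eps^{1/2}\to0$. As $\eps\to0$ and $y\to y^*$, each fixed term converges to the corresponding term for the pair $(f^ny^*,x_n^*)$. The same estimate shows that the limit defining $J$ exists, and that $\log J$ is the sum of these limiting terms. Hence, given $\delta>0$, we have $|\Jc-J|\le\delta$ and $|A(y)-A(y^*)|\le\delta$ if $Y$ and $\eps$ are small.

\smallskip
Step 3. We integrate over $z$. Let $\varphi$ be a Lipschitz cutoff supported in $Y$ and equal to $1$ near $y^*$, and let $\psi=\varphi e^{-(I-V)/\eps^2}$. Extend $\psi$ from $\Lambda$ to $\R^d$ with H\"older norm $O(\eps^{-2})$. Then $\psi(y(z))=\psi(f^Nz)+O(\eps^{-2}e^{-cN})$.

By Step 2 and Lemma~\ref{lem:laplace}, up to negligible terms, both integrals of Step 1 have the form
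\[
\big(JA(y^*)+O(\delta)\big)\,\eps\,e^{-V/\eps^2}\int d\mm\int_{\frac34\Delta}\big(\rho(z)+O(\eps^{1/2})\Lip(\rho)\big)\,\psi(f^Nz)\,dz .
\]
Apply (F3) to $\rho$, and also to a fixed bump function equal to $1$ on $\frac34\Delta$. The errors are smaller than any power of $\eps$. By Lemma~\ref{lem:disks} and \eqref{eq:lower}, the double integral is $(1+o(1))\int\psi\,d\mu$. Since $\delta$ is arbitrary and $JA(y^*)$ is the constant in \eqref{eq:rate}, the proof is complete.
\end{proof}

\subsection{Proofs of Lemmas~\ref{lem:local}--\ref{lem:laplace}}
We begin with a deterministic statement that does not use (H1) or (H2).

\begin{Lemma}\label{lem:compact}
Let $U$ be small. For $j\ge1$, let $(x^j_n,h_n^j)$ be defined for $-a_j\le n\le b_j$, where $a_j,b_j\to\infty$, and extend $h^j$ by zero. Suppose that
\[
\sup_n|x^j_{n+1}-F(x^j_n,h^j_n)|\to0,\qquad\limsup_j|h^j|^2/2\le V,
\]
that $x^j$ starts in $U$, and that its last visit is at time $0$. Then, along a subsequence, $h^j\to h$ in $H$ and $x^j_n\to x_n$ for every $n$, where $(x,h)$ is an escape path of action $V$. Moreover, $x_0\in\overline U$, $x_n\in D$ for $n\le0$, and no time $n>0$ is a visit of $x$.
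\end{Lemma}

\begin{proof}
Let $V_U$ be the infimum of the action over forward paths that start in $\overline U$ and have no later visit. Any point of $\overline U$ can be reached from $\Lambda$ in one step with a small control. So $V_U>V/2$ if $U$ is small.

Pass to a subsequence along which $h^j\to h$ weakly and $x_n^j\to x_n$ for all $n$. Since $H_0\subset B$ is compact, $(x,h)$ is a path. Its part from time $0$ on is admissible for $V_U$, so it costs at least $V_U$.

Suppose that $x_n\notin\overline U$ for all $n\le-k$. Let $n_j$ be the last time before $-k$ at which $x^j$ is in $U$. Then $n_j\to-\infty$. The limit of the sequences $(x^j_{n_j+n})_{n\ge0}$ is another path admissible for $V_U$, and it uses controls at different times. This gives $V\ge2V_U$, a contradiction.

So $x_n\in\overline U$ for arbitrarily negative $n$. Since $h_n\to0$, it follows that $\dist(x_n,\Lambda)\to0$ as $n\to-\infty$. Thus $(x,h)$ is an escape path, and $|h|^2/2\ge V$. Therefore the convergence $h^j\to h$ is strong and the action is $V$. Finally, $x$ cannot leave $D$ at a time $n\le0$, since its total action would then be at least $V+V_U$.
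\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:local}]
Borell's inequality \cite{Bog} states that if a set has Gaussian measure at least $1/2$, then its sum with the Cameron--Martin ball of radius $R$ has measure at least $1-e^{-R^2/2}$. We consider at most $5N$ steps, so $\max_n\|\omega_n\|\le\eps^{1/2}$ with probability at least $1/2$. Hence, outside an event of probability $e^{-(V+c)/\eps^2}$, we can write
\[
\omega=h+w,\qquad|h|^2/2\le V+c,\qquad\|w\|_\infty\le\eps^{1/2}.
\]
It suffices to show that for such $\omega$, and for small $c$ and $\eps$, the event $\Ec$ implies \eqref{eq:near}. If not, take counterexamples with $c\to0$ and $\eps\to0$, and apply Lemma~\ref{lem:compact} with $m_0$ in the role of time $0$. By (H1), the limit is a time shift of the instanton. As the instanton avoids $\partial U$, the limit has its last visit at $m_0$, so the shift is zero. The convergence in Lemma~\ref{lem:compact} then implies \eqref{eq:near}, a contradiction.
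\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:decide}]
For small $\eta$, the trajectory follows the instanton up to time $m$. So $m_0$ is a visit, the times in $(m_0,m]$ are not, and no $N$ consecutive earlier times are free of visits.

For type (I), $G>0$ means that $X_m\notin D$. If $G<0$, then $X_m\in D$, and $h^*_n=0$ for $n\ge m$. So the trajectory follows the $f$-orbit of $x_m^*$ and makes a visit after a bounded time.

For type (II), consider the signed distance to the stable hypersurface at each time $n\ge m$. While the trajectory is near $Q$, this distance keeps its sign and grows geometrically. If $|G|>\eps^3$, the trajectory therefore leaves a fixed small neighborhood of $Q$ after $O(\log\eps^{-1})$ steps. Since $|G|\le C\eta$, the number of these steps is large when $\eta$ is small, and $h_n^*\to0$. So the point of departure is as close as we wish to a compact piece of the branch of $W^u(Q)$ selected by the sign of $G$. By compactness, after a bounded further time the trajectory leaves $D$ without a visit if $G>0$, and makes a visit if $G<0$.
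\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:disks}]
Let $\chi_0$ be a smooth cutoff supported in $U$ and equal to $1$ near $f(\overline U)$. Put
\[
\chi=\chi_0(X_{n_0+1})\,\mathbf 1\{\|\omega_n\|\le\eta_0\text{ for }n_0<n<-N\}.
\]
Only the last assertion needs proof. The law of $X_{n_0+1}$ weighted by $\chi_0$ has a density with Lipschitz constant at most $\eps^{-C}$. By a partition of unity and Fubini's theorem, it is a mixture of measures $\rho_0\vol_{\Delta_0}$ on flat admissible disks. Here $\rho_0$ is supported in $\frac12\Delta_0$, and the integral of $\Lip(\rho_0)$ is at most $C\eps^{-C}$.

Fix the remaining noise before time $-N$, and let $\Psi$ be the composition of the corresponding $n\ge N-1$ maps. The disk $\Psi\Delta_0$ is tangent to the unstable cones and has bounded curvature. The map $\Psi^{-1}$ contracts it by $C\kappa^n$. By the usual distortion estimate, the logarithm of its Jacobian $j$ is uniformly Lipschitz. Hence the image density $\rho=j\cdot\rho_0\circ\Psi^{-1}$ satisfies
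\[
|\nabla\rho|\le C\rho+C\kappa^n\Lip(\rho_0)\,j .
\]
Cover the support of $\rho$, with bounded overlap, by sets $\frac12\Delta$, where the $\Delta\subset\Psi\Delta_0$ are admissible. Cut $\rho$ by a uniformly Lipschitz partition of unity. The Lipschitz constants of the pieces add up to at most $C\int\rho_0+C\kappa^n\Lip(\rho_0)$. It remains to integrate this bound and to note that $\kappa^N\eps^{-C}\to0$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:laplace}]
We first record a Gaussian fact. Let $q$ be a symmetric form with $|q(v,w)|\le C|v|_*|w|_*$. Let $e_i$ be its eigenvectors on a closed subspace of $H$, and let $\sigma_i$ be the signs of the eigenvalues. For independent standard Gaussian $\zeta_i$,
\[
\sum_i|q(e_i,e_i)|=\EE\,q\Big(\sum\zeta_ie_i,\sum\sigma_i\zeta_ie_i\Big)\le C\,\EE|\xi|_*^2 .
\]
So the associated operator $\Kc$ is of trace class. If $\Kc<1$, then $\EE\exp\big(\frac12q(\sum\zeta_ie_i)\big)=\det(1-\Kc)^{-1/2}$, where $q(w)$ means $q(w,w)$. The bound also shows that $A(y)$ is continuous.

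Write $h=h^N(y)$, $q=q_y$ and $\lambda=\lambda(y)$, and let $\xi$ be truncated to $[-N,m_0+N)$. For $w$ supported in this interval with $\|w\|_\infty\le\eta_1$, Taylor's formula, \eqref{eq:der} and \eqref{eq:decay} give
\begin{equation}\label{eq:taylor}
\lambda\Phi(y,h+w)=\langle h,w\rangle+\tfrac12q(w)+O\big(\|w\|_\infty|w|_*^2\big)+O(\theta^N).
\end{equation}
Also, $|h|^2/2=I(y)+O(\theta^N)$.

Put $s=\langle h,\xi\rangle/\eps$ and $\xi^\perp=\xi-\eps s\,h/|h|^2$. These variables are independent. By the Cameron--Martin formula, for any measurable set $S$,
\begin{equation}\label{eq:CM}
\PP\{\omega-h\in S\}=\frac{\eps\,e^{-|h|^2/(2\eps^2)}}{\sqrt{2\pi}\,|h|}\ \EE\int_\R e^{-s-\eps^2s^2/(2|h|^2)}\,\mathbf 1_S(w)\,ds,\qquad w=\frac{\eps^2s}{|h|^2}\,h+\eps\xi^\perp .
\end{equation}

Suppose that $\|w\|_\infty\le\eta_1$ and $\Phi(y,h+w)>a$. Then $\eps^2|s|=|\langle h,w\rangle|\le C\eta_1$. Hence
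\[
\eps^2s^2\le C\eta_1|s|,\qquad\eps|s||\xi^\perp|_*\le C\sqrt{\eta_1}\,\big(|s|+|\xi^\perp|_*^2\big).
\]
Dividing \eqref{eq:taylor} by $\eps^2$ and using these two bounds, we obtain $s\ge-R$, where
\[
R=(1+C\sqrt{\eta_1})\Big(\tfrac12\max\{q(\xi^\perp),0\}+C\sqrt{\eta_1}\,|\xi^\perp|_*^2+1\Big).
\]
The operator associated with $q(\xi^\perp)$ is a compression of $\Kc_y$. So it is at most $1-c/2$ and has bounded trace norm. By the Gaussian fact, Fernique's theorem and H\"older's inequality, if $\eta_1$ is small, there is $p>1$ such that $\EE e^{pR}\le C$ uniformly in $y$ and $\eps$. The integrand in \eqref{eq:CM} is thus dominated by the uniformly integrable function $e^{-s}\mathbf 1\{s\ge-R\}$.

To prove uniformity in the first estimate, it is enough to consider sequences $\eps\to0$ and $y\to\bar y$. For fixed $s$, almost surely $\|w\|_\infty\le\eps^{1/2}$ eventually, and \eqref{eq:taylor} gives
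\[
\eps^{-2}\lambda\big(\Phi(y,h+w)-a\big)\to s+\tfrac12q_{\bar y}(\bar\xi^\perp).
\]
Here $\bar\xi^\perp$ is the component of the untruncated noise orthogonal to $h(\bar y)$. So the expectation in \eqref{eq:CM} converges to $\EE\exp\big(\frac12q_{\bar y}(\bar\xi^\perp)\big)=\det(1-\Kc_{\bar y})^{-1/2}$. This proves the first estimate.

If $\|w\|_\infty>\eps^{1/2}$, then either $s>c\eps^{-3/2}$, or $R>c\eps^{-3/2}$, or $\|\xi^\perp\|_\infty>\frac12\eps^{-1/2}$. The first case contributes at most $e^{-c\eps^{-3/2}}$ to the expectation in \eqref{eq:CM}. The other two have probability at most $e^{-c/\eps}$, and H\"older's inequality gives the second estimate.
\end{proof}

\section{Attractors with one stable direction}\label{sec:codim}

\begin{proof}[Proof of Theorem~\ref{th:codim}]
Step 1. We integrate along the unstable plaques. This step is valid for any stable dimension. Near $y^*$, the set $\Lambda$ is a union of plaques, each of which is a graph over $p=\ell y$. Index a plaque by the point $y^*+t$ at which it meets $y^*+E$. Then $(t,p)$ are coordinates on $Y$, and $y^*=(0,p^*)$. By (F2), $d\mu=\rho(t,p)\,dp\,\nu(dt)$ with $\rho$ continuous and positive.

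The function $I(t,p)$ is smooth in $p$, with derivatives continuous in $(t,p)$. By (H2), $\partial_p^2I(0,p^*)$ is positive definite. Put $i(t)=\min_pI(t,p)$. This function is continuous, and $i(t)>V$ for $t\ne0$. The Laplace method in $p$ gives a constant $c_1>0$ such that
\begin{equation}\label{eq:transversal}
\int_Ye^{-I/\eps^2}d\mu=(c_1+o(1))\,\eps^u\int e^{-i(t)/\eps^2}\nu(dt).
\end{equation}

\smallskip
Step 2. Now $E$ is a line, which we identify with $\R$. We claim that
\begin{equation}\label{eq:linear}
i(t)=V+(c_2+o(1))\,t\quad\text{as }t\to0,\qquad c_2\ne0 .
\end{equation}
Let $(t,p,h)\to(0,p^*,h^*)$ with $t\ne0$, where $h$ satisfies the bound \eqref{eq:decay}. For $n\le0$, put
\[
x_n^t=x_n((t,p),h),\quad y_n^t=f^n(t,p^*),\quad a_n=x^t_n-x_n^0,\quad b_n=y_n^t-y_n^0 .
\]
Then $a_0\in E$ and $b_0=t$. By (F1), $|x_n^t-y_n^t|\le C\theta^{|n|}$, and this distance is also uniformly small. We can write $a_{n+1}=A_na_n$ and $b_{n+1}=B_nb_n$, where $A_n$ and $B_n$ are averages of derivatives over segments. They satisfy $\|A_n-B_n\|\le C\theta^{|n|}$.

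Fix a small $\delta>0$, and let $n(t)$ be the first time, going backwards, at which $|b_n|>\delta$. Then $n(t)\to-\infty$. Until that time, $A_n^{-1}$ and $B_n^{-1}$ preserve the stable cone and contract directions in it. So the lines spanned by $a_n$ and $b_n$ make an angle that is uniformly small and $O(\theta^{|n|})$. Consequently,
\[
\log\frac{|a_{n+1}|}{|a_n|}-\log\frac{|b_{n+1}|}{|b_n|}=O(\theta^{|n|}),\qquad n(t)\le n<0 .
\]
For each fixed $n$, this expression has a limit. At time $n(t)$, we have $a_n-b_n\to0$ and $|b_n|>\delta$. Summing over $n$ and using dominated convergence, we obtain
\begin{equation}\label{eq:secant}
x_0^t-x_0^0=(c_3+o(1))\,t,\qquad c_3>0 .
\end{equation}

The differential of $G(x_m,h^*)$ with respect to $x_0$ is nonzero. It vanishes on the tangent plane of $p\mapsto x_0((0,p),h^*)$, because $\partial_p\Phi=0$ at the minimum. This plane is complementary to $E$, so the differential is nonzero on $E$. By \eqref{eq:secant},
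\[
\Phi((t,p),h)-\Phi((0,p),h)=(c_4+o(1))\,t,\qquad c_4\ne0 .
\]
Use the pair $(p^*,h^*)$ on the plaque $t$, and restore the constraint $\Phi=0$ by moving $h^*$ in the direction $\nabla_h\Phi$. This gives $i(t)\le V-\lambda(y^*)c_4t+o(t)$. Using the minimizing pair of the plaque $t$ on the plaque $0$ in the same way gives the opposite inequality. This proves \eqref{eq:linear}.

\smallskip
Step 3. We find the periodic orbit, by an argument that goes back to \cite{NP}. Since $i\ge V$, relation \eqref{eq:linear} shows that all plaques near $y^*$ lie on one side of the plaque of $y^*$. Thus $y^*$ is an endpoint of a \emph{gap}, that is, of an open stable arc disjoint from $\Lambda$.

Gaps are stretched by $f^{-1}$. So for all large $n$, the point $f^{-n}y^*$ borders a gap of a fixed length. Cover $\Lambda$ by finitely many product boxes. In each of them, only finitely many plaques border such gaps. Hence two of the points $f^{-n}y^*$ lie on the same plaque, and $W^u(y^*)$ is invariant under some $f^k$. The map $f^{-k}$ contracts this leaf and has a fixed point $O$ in it. By the local product structure, every point of $W^u(O)$ borders a gap.

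\smallskip
Step 4. We use the self-similarity at $O$. Choose a smooth coordinate $s$ on $W^s_{\rm loc}(O)$ in which $f^k$ is the map $s\mapsto\alpha s$ and $\Lambda$ lies in $\{s\ge0\}$. Let $\nu_O$ be the transversal measure of (F2) on this curve, normalized so that the densities on the plaques are equal to $1$ on the curve. Let $j(s)$ be the unstable Jacobian of $f^k$. It is H\"older, and $j(0)=\beta$.

The invariance of $\mu$ gives $\nu_O(\alpha S)=\int_Sj^{-1}d\nu_O$ for Borel sets $S$. Therefore the measure
\[
\nu_\infty(ds)=\prod_{n\ge0}\frac{\beta}{j(\alpha^ns)}\ \nu_O(ds)
\]
satisfies $\nu_\infty(\alpha S)=\nu_\infty(S)/\beta$. We extend it to $[0,\infty)$ by this rule. It has no atom at $0$, and it is nonzero because $\mu$ has full support. The scaling rule gives
\[
L(a):=\int_0^\infty e^{-s/a}\nu_\infty(ds)=a^{\log\beta/|\log\alpha|}\,\Theta_0(\log a),\qquad a>0,
\]
where $\Theta_0$ is continuous, positive, and periodic with period $|\log\alpha|$.

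The holonomy along unstable leaves from $W^s_{\rm loc}(O)$ to $y^*+E$ is a composition of local holonomies and an iterate of $f$. The argument leading to \eqref{eq:secant}, with $h=0$, shows that local holonomies have a nonzero derivative. So $t=(c_5+o(1))s$ with $c_5\ne0$. By (F2), the holonomy carries $\nu_\infty$ to $\nu$, up to a continuous positive density. Combining this with \eqref{eq:linear} and the uniform continuity of $\Theta_0$, we find constants $c_6,c_7>0$ such that
\[
\int e^{-i(t)/\eps^2}\nu(dt)=(c_6+o(1))\,e^{-V/\eps^2}L(c_7\eps^2).
\]
Together with \eqref{eq:rate} and \eqref{eq:transversal}, this gives the asserted formula. The function $\Theta(x)$ is a positive multiple of $\Theta_0(2x+\log c_7)$.

It remains to show that $\Theta_0$ is not constant. If it were, uniqueness for Laplace transforms would make $\nu_\infty$ a multiple of $s^{\log\beta/|\log\alpha|-1}ds$, which has full support in $(0,\infty)$. But $W^u(O)$ is dense in $\Lambda$, so it crosses $W^s_{\rm loc}(O)$ at some $s>0$. That point borders a gap, and the gap has measure zero.
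\end{proof}

\section{Density of the assumptions}\label{sec:dense}

\begin{proof}[Proof of Proposition~\ref{prop:dense}]
In model (a), a path determines its controls by $h_n=x_{n+1}-f(x_n)$. We consider paths only up to their exit from $D$. Minimizing escape paths exist by Lemma~\ref{lem:compact}, and they satisfy the Euler--Lagrange equation
\begin{equation}\label{eq:EL}
h_{n-1}=Df(x_n)^\top h_n .
\end{equation}
This is a second order recursion for $x$, solvable in both directions. So $h_n\ne0$ before the exit. By minimality, the points $x_n$ are distinct and lie outside $\Lambda$. If two minimizers share a point of $D$, then exchanging their pasts gives minimizers, and \eqref{eq:EL} at that point shows that they coincide.

Let $(x,h)$ be the given minimizer. Fix a very negative $k$ and a small ball $W\subset U$ centered at $x_k$. We claim the following, provided that $W$ is small and $\tilde f$ is close to $f$. Every escape path for $\tilde f$ that has action at most $V$ and enters $W$ is, after a time shift, close to $(x,h)$, and it is in $W$ only at time $k$.

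Indeed, apply Lemma~\ref{lem:compact} to a sequence of such paths, with $W$ shrinking and $\tilde f\to f$. The controls converge strongly, so the paths are uniformly close to $\Lambda$ at very negative times. Hence the times spent in $W$ are at bounded distance from the last visit. The limit is then a minimizer passing through $x_k$, so it is a shift of $x$.

First let $f_1=f+s_1\psi h_k$, where $s_1>0$ is small and $\psi\ge0$ is a bump function supported in $W$ with $\psi(x_k)=1$. For $f_1$, the path $x$ has action less than $V$, while escape paths that avoid $W$ have action at least $V$. So all minimizers for $f_1$ enter $W$ and are close to $x$. Let $x'$ be one of them. The proof of Lemma~\ref{lem:decide} shows that $G\ge0$ along it, and minimality forces $G=0$. The other requirements in (I) and (II) are open conditions, so $x'$ has the same type as $x$.

Next let $f_2=f_1-s_2\varphi h_k$, where $s_2>0$ is small. The smooth function $\varphi\ge0$ is positive exactly on $W\setminus\{x'_k\}$ and has a nondegenerate zero at $x_k'$. By the claim, an escape path $x''$ for $f_2$ that has action at most $V$ and enters $W$ has its control at time $k$ close to $h_k$. So its action for $f_2$ exceeds its action for $f_1$ by at least $cs_2\varphi(x''_k)$. Therefore every minimizer for $f_2$ is a minimizer for $f_1$ passing through $x_k'$, and it equals $x'$. This is (H1).

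The second variation at $x'$ for $f_2$ is the nonnegative second variation for $f_1$ plus a term that is at least $c|\delta x_k|^2$. So a null variation has $\delta x_k=0$. Its parts before and after time $k$ are then separately null for $f_1$, and each of them solves the linearization of \eqref{eq:EL}. Each part vanishes at two consecutive times, so both are zero. This is (H2).
\end{proof}

\end{document}
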